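\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Cyclic ray connections in quadratic matings]{Cyclic ray connections and Moore obstructions in matings of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the formal mating of two quadratic polynomials with connected, locally connected Julia sets contains a closed loop of external rays if and only if the polynomials belong to conjugate limbs of the Mandelbrot set. No assumption is made on the critical orbits. We also show that, outside conjugate limbs, the space obtained by collapsing the ray classes is a sphere whenever it is Hausdorff. Thus the Moore obstruction to quadratic mating occurs only where the quadratic mating conjecture predicts it.
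\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Mating was introduced by Douady and Hubbard \cite{Douady} to explain why the Julia sets of many rational maps look like two polynomial Julia sets glued together. Rees, Shishikura and Tan \cite{Rees,Shishikura,Tan} proved that two postcritically finite quadratic polynomials can be mated exactly when they do not lie in conjugate limbs of the Mandelbrot set. The quadratic mating conjecture asserts the same for all quadratic polynomials with locally connected Julia sets; see \cite{Milnor93}, \cite[Conjecture~2.4]{Jung} and the survey \cite{Questions}.

The gluing can fail to produce a sphere for two reasons \cite{PM}. The quotient may not be Hausdorff. Or it may be Hausdorff while some collapsed set separates the sphere, which is called a Moore obstruction. A closed loop of external rays is the basic example of a separating set. In this paper we determine exactly when such loops occur, and we rule out Moore obstructions outside conjugate limbs. We do not decide when the quotient is Hausdorff, and we do not construct rational maps.

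\subsection{Definitions}

Throughout, $P(z)=z^2+p$ and $Q(z)=z^2+q$ have connected, locally connected Julia sets. We write $K_P$ and $J_P$ for the filled Julia set and the Julia set of $P$, and $\gamma_P(t)$ for the landing point of the external ray of angle $t\in\R/\Z$. The map $\gamma_P$ is continuous and onto $J_P$, and $P(\gamma_P(t))=\gamma_P(2t)$. The \emph{angles} of $z\in J_P$ are the elements of $\gamma_P^{-1}(z)$. We call $z$ \emph{biaccessible} if it has at least two angles, and \emph{precritical} if $P^{\circ n}(z)=0$ for some $n\geq0$. Periodic points count as preperiodic.

\begin{defn}
Let $\rho\in\R/\Z$ be non-zero. If $\rho$ is rational, $\M_\rho$ denotes the $\rho$-limb of the Mandelbrot set $\M$, including its root. If $\rho$ is irrational, $\M_\rho$ consists of the single parameter having a fixed point of multiplier $e^{2\pi i\rho}$. We say that $P$ and $Q$ lie in \emph{conjugate limbs} if $p\in\M_\rho$ and $q\in\M_{-\rho}$ for some $\rho$.
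\end{defn}

The irrational limbs have to be included, because a Siegel polynomial cannot be mated with its complex conjugate; compare \cite{YZ}. We will use the following known facts.

\begin{itemize}
\item[(P1)] $P$ has no Cremer cycle. A point of $J_P$ is preperiodic if and only if one, or equivalently each, of its angles is rational. If one angle of a point is periodic, then all its angles are periodic with the same period. If $z\neq0$, doubling maps the angles of $z$ bijectively onto those of $P(z)$. See \cite[\S18]{MilnorBook}.

\item[(P2)] A point with three or more angles is preperiodic or precritical \cite{Thurston}. Together with (P1), this shows that every point has finitely many angles.

\item[(P3)] Either $P$ has an attracting fixed point, or $p=1/4$, or $p$ lies in exactly one limb $\M_\rho$. If $\rho=r/s$ in lowest terms, the fixed point $\alpha_P$ has $s\geq 2$ angles, which form a periodic orbit depending only on $\rho$. The corresponding set for $-\rho$ is its negative. The rays at $\alpha_P$ cut out a sector which contains the critical value but not the critical point, and the angles in this sector are those of the parameter rays in the wake of $\M_\rho$. See \cite{Hubbard,MilnorOrbits}.

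\item[(P4)] Suppose we are given a finite, non-empty set of pairs of distinct periodic rays, and each pair lands together for $P$. Then $p$ lies in a rational limb, and the same pairs land together for some postcritically finite polynomial in that limb. Indeed, by \cite[Theorem~1.2]{MilnorOrbits}, $p$ lies in the wake of each orbit portrait involved or at its root. These wakes are nested, and we may take the centre of any hyperbolic component in the smallest one.

\item[(P5)] Let $\theta$ be strictly preperiodic, and let $P'$ be the postcritically finite polynomial at which the parameter ray of angle $\theta$ lands. Suppose that, for every $n\geq0$, the angles $2^nt$ and $2^nt'$ lie in the same component of $\R/\Z\setminus\{\theta/2,(\theta+1)/2\}$. Then $\gamma_{P'}(t)=\gamma_{P'}(t')$. See \cite{BFH}.

\item[(P6)] If $p\in\M_\rho$ with $\rho$ irrational, the boundary of the Siegel disc is a Jordan curve through the critical point, on which $P$ is conjugate to rotation by $\rho$, preserving orientation. Moreover, every biaccessible point is precritical. See \cite{Zakeri}.
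\end{itemize}

\subsection{Matings}

Add a circle at infinity to the plane of each polynomial, and glue the point of angle $t$ for $P$ to the point of angle $-t$ for $Q$. The result is a sphere $S$, and $P$ and $Q$ together define a degree two branched covering $F\colon S\to S$, the \emph{formal mating}. We denote its critical points by $c_P,c_Q$ and its critical values by $v_P,v_Q$. The common circle at infinity is the \emph{equator} $E$. We identify $E$ with $\R/\Z$ using the angles of $P$. Then $F^{-1}(E)=E$, and $F$ acts on $E$ by doubling.

For $t\in E$, the \emph{ray} $R(t)$ is the closed arc which runs from $\gamma_P(t)$ to $\gamma_Q(-t)$ along the two external rays, crossing $E$ at $t$. The rays are the edges of a locally finite graph with vertex set $J_P\sqcup J_Q$, the \emph{ray graph}. Its connected components, in the sense of graph theory, are the \emph{ray classes}. The \emph{angles} of a subgraph are its points on $E$.

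\begin{defn}
A \emph{loop}, or cyclic ray connection, is a simple cycle in the ray graph. Its \emph{length} is the number of its rays. A ray class $A$ is \emph{periodic} if $F^{\circ k}(A)\subset A$ for some $k\geq1$.
\end{defn}

A loop is a Jordan curve which crosses $E$ at each of its angles. The map $F$ sends each ray class onto a ray class. By (P1), the angles of a class are either all rational or all irrational, and a class with a periodic angle is finite. The class of $R(0)$ has no other ray.

\emph{Ray equivalence} is the equivalence relation on $S$ whose non-trivial classes are the ray classes. The quotient is Hausdorff if and only if this relation is closed. We say that the \emph{topological mating exists} if the quotient is a sphere. In that case $F$ induces a branched covering of the quotient \cite{PM}.

\begin{thm}[Moore \cite{Moore}; see \cite{PM}]\label{t:moore}
If ray equivalence is closed and no ray class separates $S$, then the topological mating exists.
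\end{thm}

\begin{thm}[Epstein; see {\cite[Proposition~4.12]{PM}} and {\cite[\S2.3]{Jung}}]\label{t:epstein}
If the ray graph contains a loop or an infinite simple path, then the topological mating does not exist.
\end{thm}

\begin{thm}[Rees, Shishikura, Tan \cite{Rees,Shishikura,Tan}]\label{t:rst}
If $P$ and $Q$ are postcritically finite and do not lie in conjugate limbs, then the topological mating exists. In particular, every ray class is a finite tree.
\end{thm}

The last sentence follows from Theorem~\ref{t:epstein} and the local finiteness of the ray graph.

Beyond the postcritically finite case, loops have been excluded for particular families, in the course of constructing their matings. These include geometrically finite polynomials \cite{HT}, Siegel polynomials of bounded type \cite{YZ}, and matings with the basilica \cite{AY,Dudko}. Jung \cite{Jung} and Sodr\'e \cite{Sodre} bound the length of ray connections for large classes of pairs, by restricting the connections between the two Hubbard trees. Periodic ray classes were analysed by Sharland \cite{Sharland}, and Jung \cite[\S2.3]{Jung} extended that analysis to irrational classes. As far as we know, loops of irrational rays have not previously been excluded for arbitrary pairs.

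\subsection{Main results}

\begin{mthm}\label{main1}
Let $P$ and $Q$ be quadratic polynomials with connected, locally connected Julia sets. The formal mating contains a loop if and only if $P$ and $Q$ lie in conjugate limbs.
\end{mthm}

An infinite ray class could separate the sphere without containing a loop, as the Warsaw circle does. Our second theorem excludes this when the relation is closed.

\begin{mthm}\label{main2}
Let $P$ and $Q$ be quadratic polynomials with connected, locally connected Julia sets. The topological mating exists if and only if $P$ and $Q$ do not lie in conjugate limbs and ray equivalence is closed.
\end{mthm}

The main difficulty is that a loop of irrational rays never returns to itself, so it does not give a Levy cycle. We measure a region of $S$ by the length of the equator inside it. Going forward, a wandering loop must eventually enclose both critical values in a region of measure at most $1/3$. Going backward along suitable branches, this region grows, and its boundary converges to a loop of rational rays. Theorem~\ref{t:rst} then applies. This is carried out in Section~\ref{s:traps}. A loop may also be folded onto an arc joining the critical values, and we treat that case in Section~\ref{s:critical}. Theorem~\ref{main2} is proved in Section~\ref{s:closed}.

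The use of length is modelled on Thurston's treatment of leaves in a quadratic lamination \cite{Thurston}. Pulling back the side of a curve that is free of critical values is a basic step in the work of Rees and Tan on Levy cycles \cite{Tan}.

\section{Trapping the critical values}\label{s:traps}

We begin with loops of rational rays, to which the other cases will be reduced.

\begin{lem}\label{l:fold}
If $C$ is a loop and $F(C)$ contains no loop, then $F(C)$ contains both critical values.
\end{lem}

\begin{proof}
The set $F(C)$ is a finite tree. The preimage of a tree containing at most one critical value consists of one or two trees, so it cannot contain $C$.
\end{proof}

\begin{lem}\label{l:rational}
If there is a loop of rational rays, then $P$ and $Q$ lie in conjugate limbs.
\end{lem}

\begin{proof}
Suppose first that the image of some rational loop contains no loop. By Lemma~\ref{l:fold} both critical values have rational angles. So $P$ and $Q$ are postcritically finite, and Theorem~\ref{t:rst} applies.

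Otherwise we may repeatedly pass to a loop in the image, until we reach a loop of periodic rays. By (P4) there are postcritically finite polynomials $P'$ and $Q'$, in the same limbs as $P$ and $Q$, for which consecutive rays of this loop still land together. These rays form a closed walk without repeated edges, so the formal mating of $P'$ and $Q'$ contains a loop. Theorem~\ref{t:rst} applies to $P'$ and $Q'$.
\end{proof}

We will take limits of loops in the following way.

\begin{lem}\label{l:limit}
Let $C_j$ be a sequence of loops of the same length $L$. After passing to a subsequence, the angles of $C_j$, listed in their order along the loop, converge to angles $t_1,\ldots,t_L$ such that $R(t_1),\ldots,R(t_L)$ is a closed walk in the ray graph. In particular, the limit angles belong to one ray class.
\end{lem}

\begin{proof}
Start each list with two rays which meet in $J_P$. The statement follows from the compactness of $E$ and the continuity of $\gamma_P$ and $\gamma_Q$.
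\end{proof}

\subsection{Walls and traps}

For a Borel set $V\subset S$, let $\mu(V)$ be the Lebesgue measure of $V\cap E$, so that $\mu(S)=1$. If $F$ is injective on $V$, then $\mu(F(V))=2\mu(V)$.

\begin{defn}
A \emph{wall} is a connected subgraph of the ray graph which has at least one ray and is compact as a subset of $S$. A \emph{trap} is a pair $(C,D)$, where $C$ is a wall whose ray class is not periodic, and $D$ is a component of $S\setminus C$ with
\[
 v_P,v_Q\in D \qquad\text{and}\qquad \mu(D)\leq 1/3 .
\]
\end{defn}

For Theorem~\ref{main1} we only need walls which are loops. Infinite walls will be needed in Section~\ref{s:closed}. Every wall has countably many rays, and so has measure zero.

\begin{lem}\label{l:positive}
Let $V$ be a non-empty open set whose boundary lies in a finite union of walls. Then $\mu(V)>0$.
\end{lem}

\begin{proof}
Consider the rays which belong to none of these walls, with their endpoints removed. They are dense in $S\setminus(K_P\cup K_Q)$, and each lies in $V$ or is disjoint from $V$. If one lies in $V$, then $V$ meets $E$ in a non-empty open set. If none does, then $V\subset K_P\cup K_Q$. In that case $\partial V$ consists of vertices of the walls. This is impossible, because a countable set does not separate the sphere.
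\end{proof}

The following description of preimages will be used twice. Let $C$ be a wall, and let $D$ be a component of $S\setminus C$ containing both critical values. The set $H=S\setminus D$ is compact and connected. Choose an arc in $D$ joining the critical values. On its complement $F$ has two inverse branches $g_0$ and $g_1$. The sets $H_i=g_i(H)$ are disjoint, and
\[
 F^{-1}(H)=H_0\cup H_1,\qquad \mu(H_i)=\frac{1-\mu(D)}{2}.
\]
Each $g_i(C)$ is a wall containing $\partial H_i$. Since $F^{-1}(D)$ is connected, so is $S\setminus H_i$. Hence the components of $S\setminus g_i(C)$ are $S\setminus H_i$ and the sets $g_i(V)$, where $V\neq D$ is a component of $S\setminus C$.

\begin{lem}\label{l:forward}
Let $C_0,C_1,\ldots$ be walls which separate $S$, contain no critical value, and lie in non-periodic classes. Suppose that $F$ maps each $C_n$ homeomorphically onto $C_{n+1}$. Then there is a trap of the form $(C_n,D)$.
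\end{lem}

\begin{proof}
Let $n\geq1$. The map $F$ is injective on $C_{n-1}$, which contains no critical point. So $F$ has an inverse branch on a neighbourhood of $C_n$. If $C_n$ separated the critical values, this neighbourhood would contain a Jordan curve separating them, and $F$ has no inverse branch on such a curve. Hence both critical values lie in one component $D_n$ of $S\setminus C_n$.

Put $H^n=S\setminus D_n$. We have $\mu(H^n)>0$ by Lemma~\ref{l:positive}, since $C_n$ separates $S$. Let $g$ be the inverse branch on $H^{n+1}$ which takes $C_{n+1}$ to $C_n$. By the description above, either
\[
 H^n=g(H^{n+1}) \qquad\text{or}\qquad D_n\subset g(H^{n+1}).
\]
In the first case $\mu(H^{n+1})=2\mu(H^n)$, which cannot hold for every $n$. In the second case $2\mu(D_n)+\mu(D_{n+1})\leq1$, so $D_n$ or $D_{n+1}$ has measure at most $1/3$.
\end{proof}

\subsection{Enlarging a trap}

The next proposition is the main step of the paper.

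\begin{prop}\label{p:enlarge}
Let $(C,D)$ be a trap. There are a trap $(C',D')$ with $D\subset D'$ and an integer $k\geq2$ with $2^k\leq 2/\mu(D)$ such that $F^{\circ k}$ maps $C'$ homeomorphically onto $C$.
\end{prop}

\begin{proof}
Put $m=\mu(D)$, so that $0<m\leq1/3$, and define $H$, $g_i$ and $H_i$ as above. Since the class of $C$ is not periodic, any wall which maps onto $C$ under a positive iterate of $F$ is disjoint from $C$. Such a wall therefore lies either in $D$ or in $H$.

We first show that $D$ lies in $H_0$ or in $H_1$. Suppose that $g_i(C)\subset D$. Then the connected set $H$ misses $\partial H_i$. It cannot lie in $H_i$, whose measure is smaller, so it is disjoint from $H_i$. Thus $H_i\subset D$. Lemma~\ref{l:positive}, applied to $D\setminus H_i$, gives $m>(1-m)/2$, which contradicts $m\leq1/3$.

So $g_i(C)\subset H$ for both $i$. Then $D$ misses $\partial H_i$, and so it lies in $H_i$ or is disjoint from $H_i$. If it were disjoint from both, we would have $F(D)\subset D$. This is impossible, since $D$ contains an arc of $E$ and some image of this arc is all of $E$. After relabelling, we have $D\subset H_0$. Write $g=g_0$.

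Let $B_0=g(C)$ and $O_0=S\setminus H_0$. Both lie in $H$, and $\mu(O_0)=(1+m)/2$. As long as $B_{n-1}\cup O_{n-1}\subset H$, define
\[
 B_n=g(B_{n-1}),\qquad O_n=g(O_{n-1}).
\]
Then $B_n$ is a wall, $O_n$ is a component of its complement, and $\mu(O_n)=(1+m)2^{-n-1}$. The sets $O_n$ are pairwise disjoint, because $g$ is injective and its image $H_0$ misses $O_0$.

Suppose $O_n$ is defined, where $n\geq1$. Then $D,O_0,\ldots,O_{n-1}$ are pairwise disjoint, so
\[
 m+(1+m)(1-2^{-n})\leq1 .
\]
Rearranging gives
\begin{equation}\label{e:big}
 \mu(O_n)\geq m .
\end{equation}
We claim that $B_n\subset H$. If not, then $B_n\subset D$, and $H$ misses $\partial O_n$. Now $H$ contains $O_0$, so it does not lie in $O_n$. Hence $\overline{O_n}\subset D$, and Lemma~\ref{l:positive} gives $\mu(O_n)<m$, contrary to \eqref{e:big}.

Thus $D$ misses $\partial O_n$. Either $D\subset O_n$, or $O_n\subset H$ and the construction continues. By \eqref{e:big} it cannot continue for ever. So $D\subset O_n$ for some $n\geq1$, and we set
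\[
 (C',D')=(B_n,O_n),\qquad k=n+1 .
\]
We have $\mu(D')\leq(1+m)/4\leq1/3$. The class of $C'$ is not periodic, since it maps onto the class of $C$. Finally, \eqref{e:big} gives $2^k\leq(1+m)/m\leq2/m$.
\end{proof}

Applying the proposition repeatedly to a trap $(C_0,D_0)$ gives traps $(C_j,D_j)$ and a \emph{bounded} sequence of integers $k_j\geq2$ such that
\begin{equation}\label{e:sequence}
 D_j\subset D_{j+1},\qquad F^{\circ k_j}\colon C_{j+1}\to C_j \text{ is a homeomorphism}.
\end{equation}

\begin{prop}\label{p:closing}
If there is a trap whose wall is a loop, then there is a loop of rational rays.
\end{prop}

\begin{proof}
In \eqref{e:sequence}, all the $C_j$ are loops of the same length $L$. Each $D_j\cap E$ consists of $L/2$ open arcs, whose endpoints are the angles of $C_j$. The increasing union $U=\bigcup_j(D_j\cap E)$ therefore has at most $L/2$ components, and its measure is at most $1/3$.

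Let $X$ be the set of limits of sequences $t_i$, where $t_i$ is an angle of $C_{j_i}$ and $j_i\to\infty$. A point of $U$ has a neighbourhood which lies in $D_j$ for all large $j$. So $X\subset\overline U\setminus U$, and $X$ is finite. Since the $k_j$ are bounded, \eqref{e:sequence} shows that each $t\in X$ satisfies $2^kt\in X$ for some $k\geq2$. Hence every element of $X$ is rational.

By Lemma~\ref{l:limit}, a subsequence of the $C_j$ converges to a closed walk with angles in $X$. Choose $u\in U$ and $u'\in E\setminus\overline U$, and let $I$ be an arc of $E$ joining them. For large $j$ the points $u$ and $u'$ lie on different sides of $C_j$, so $I$ contains an odd number of angles of $C_j$. Neither endpoint of $I$ lies in $X$. Therefore $I$ contains an odd number of angles of the limit walk, counted with multiplicity, and some ray is traversed an odd number of times. A closed walk in a tree traverses each edge an even number of times. So the limit walk contains a loop.
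\end{proof}

\section{Ray connections between the critical values}\label{s:critical}

In this section we suppose that $v_P$ and $v_Q$ lie in the same ray class $A$. Let $\kappa$ be a simple path of rays from $v_P$ to $v_Q$. Then $Z=F^{-1}(\kappa)$ is a loop through both critical points. If $A$ is rational, Lemma~\ref{l:rational} shows that $P$ and $Q$ lie in conjugate limbs. We now reach the same conclusion when $A$ is irrational. The argument depends on whether $A$ is periodic.

\subsection{The non-periodic case}

\begin{prop}\label{p:nonperiodic}
If $A$ is irrational and not periodic, then $P$ and $Q$ lie in conjugate limbs.
\end{prop}

\begin{proof}
The loop $Z$ bounds two open discs $L_0$ and $L_1$. Each has measure $1/2$ and is mapped homeomorphically onto $S\setminus\kappa$. Since $A$ is not periodic, $\kappa$ is disjoint from all its iterated preimages. In particular it misses $Z$, and we may assume $\kappa\subset L_0$. Let
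\[
 g\colon S\setminus\kappa\to L_0,\qquad h\colon S\setminus\kappa\to L_1
\]
be the inverse branches of $F$.

Put $O_0=L_1$, and define $O_n=g(O_{n-1})$ as long as $\overline{O_{n-1}}$ misses $\kappa$. Then $O_n$ is a disc of measure $2^{-n-1}$, bounded by the loop $Z_n=g^{\circ n}(Z)$. This loop misses $\kappa$, and its class is not periodic. If $\kappa\subset O_n$ for some $n\geq1$, then $(Z_n,O_n)$ is a trap, and we are done by Proposition~\ref{p:closing} and Lemma~\ref{l:rational}.

We may therefore assume that every $O_n$ is defined and that $\overline{O_n}\cap\kappa=\varnothing$. The discs $O_n$ are pairwise disjoint and have total measure $1$, so their union is dense in $E$. Consequently:
\begin{itemize}
\item[$(*)$] if $t\in E$ lies in none of the sets $\overline{O_n}$, then every neighbourhood of $t$ contains angles of $Z_n$ for infinitely many $n$.
\end{itemize}

Let $Y$ be a ray class with periodic angles such that $F(Y)=Y$. It is finite and rational, so it misses $Z$ and $\kappa$. We claim that $Y\subset L_1$.

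Suppose instead that $Y\subset L_0$. Then $Y$ misses every $\overline{O_n}$, because $F^{\circ n}(\overline{O_n})=\overline{L_1}$. Choose $\varepsilon>0$ smaller than half the distance between the angles of $Y$ and those of $\kappa$. By $(*)$ and Lemma~\ref{l:limit}, there is an $n$ such that every angle of $Z_n$ is within $\varepsilon$ of an angle of $Y$. The branch $g$ permutes the angles of $Y$, and it halves distances on the $\varepsilon$-neighbourhood of each. So the angles of $Z_n$ accumulate only on those of $Y$ as $n\to\infty$. This contradicts $(*)$, applied to an angle of $\kappa$, and proves the claim.

It follows that $Y=h(Y)$, so $Y$ lies in each of the discs $h^{\circ n}(L_1)$. Such a disc has measure $2^{-n-1}$ and is bounded by the loop $h^{\circ n}(Z)$. Hence each angle of $Y$ is within $2^{-n-1}$ of an angle of this loop. By Lemma~\ref{l:limit}, there is at most one such class $Y$, and it must be the class of $R(0)$.

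By (P3), neither $p$ nor $q$ can lie in a rational limb, since the class of $\alpha_P$ or $\alpha_Q$ would be a second such class. Both critical values lie in the Julia sets, so neither polynomial has an attracting or parabolic fixed point. Thus $p\in\M_\rho$ and $q\in\M_{\rho'}$ with $\rho$ and $\rho'$ irrational.

An interior vertex of $\kappa$ would be biaccessible, and hence precritical by (P6). Some forward image of $A$ would then contain a critical value, making $A$ periodic. So $\kappa$ is a single ray $R(\theta)$. By (P6), the angles $2^n\theta$ have the same cyclic order as the points $n\rho$, and the angles $-2^n\theta$ have the same cyclic order as the points $n\rho'$. Therefore $\rho'=-\rho$.
\end{proof}

\subsection{The periodic case}

Here the preimages of $\kappa$ may cross $\kappa$, and the previous argument breaks down. Instead we transfer an infinite piece of $A$ to a postcritically finite mating. The following lemma is a form of the familiar monotonicity of quadratic laminations; compare \cite{Thurston,Sodre}.

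\begin{lem}\label{l:persist}
Suppose that $v_P\in J_P$ is biaccessible and not preperiodic. Then $p$ lies in a rational limb, and this limb contains a postcritically finite polynomial $P'$ with the following property. If $z\in J_P$ has exactly two angles $t,t'$ and is not precritical, then
\[
 \gamma_{P'}(2^nt)=\gamma_{P'}(2^nt')\qquad\text{for all sufficiently large } n .
\]
\end{lem}

\begin{proof}
The point $v_P$ is not precritical, since it is not periodic. So it has exactly two angles by (P2), and $p$ lies in a rational limb by (P3) and (P6).

Let $x\neq c_P$ be a point with exactly two angles. Its rays cut the plane into two sectors. Write $I(x)$ for the open arc of angles belonging to the sector which does not contain $c_P$. Put $W=I(v_P)$, and let $w$ be its length. By (P3), $W$ lies in the arc of angles of the wake containing $p$. Choose a strictly preperiodic $\theta\in W$, and let $P'$ be as in (P5). It lies in the same limb as $P$.

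The four angles of $c_P$ cut the circle into four arcs. Two of them have length $w/2$ and map bijectively onto $W$; we call these the inner arcs. The two outer arcs map bijectively onto the complement of $\overline W$.

Let $z_n=P^{\circ n}(z)$, and let $\ell_n$ be the length of $I(z_n)$. The closure of $I(z_n)$ lies in one of the four open arcs. If this is an inner arc, the image of $I(z_n)$ lies in $W$ and equals $I(z_{n+1})$. If it is an outer arc, then $I(z_{n+1})$ is either the image of $I(z_n)$ or the complementary arc, which contains $W$. In all cases
\[
 \ell_{n+1}\geq\min(2\ell_n,w).
\]
So $\ell_n\geq w$ for all large $n$, and from then on both angles of $z_n$ lie in one outer arc. The angles $\theta/2$ and $(\theta+1)/2$ lie in the inner arcs. The lemma now follows from (P5).
\end{proof}

The next proof joins a path in a periodic class to its own forward images. This device is used in \cite{Sharland} and \cite[\S2.3]{Jung}.

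\begin{prop}\label{p:periodic}
If $A$ is irrational and periodic, then $P$ and $Q$ lie in conjugate limbs.
\end{prop}

\begin{proof}
Suppose $F^{\circ k}(A)\subset A$. Choose a finite connected subgraph $G\subset A$ containing $v_P$, $v_Q$ and $F^{\circ k}(v_P)$. No vertex of $G$ is preperiodic, so the orbit of each vertex meets a critical point at most once. Choose $N$ so large that $F^{\circ Nk}(G)$ has no precritical vertex, and put
\[
 \Lambda_N=\bigcup_{j\geq N}F^{\circ jk}(G).
\]
Consecutive sets in this union meet, so $\Lambda_N$ is a connected graph. It is infinite, because its angles are irrational. By (P2), each of its vertices has at most two angles. Hence $\Lambda_N$ is an infinite simple path, and all but at most one of its vertices are biaccessible.

The path contains infinitely many points from the orbit of each critical value, and these orbits avoid the critical points. By (P1), both $v_P$ and $v_Q$ are biaccessible. Lemma~\ref{l:persist} now gives postcritically finite polynomials $P'$ and $Q'$ in the same limbs as $P$ and $Q$.

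Apply that lemma to the finitely many biaccessible vertices of $F^{\circ Nk}(G)$. For $N'$ large enough, any two consecutive rays of $\Lambda_{N'}$ also land together in the formal mating of $P'$ and $Q'$. That mating therefore has an infinite ray class. By Theorem~\ref{t:rst}, $P'$ and $Q'$ lie in conjugate limbs, and so do $P$ and $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}

\begin{proof}[Proof of Theorem~\ref{main1}]
Suppose that $p\in\M_\rho$ and $q\in\M_{-\rho}$. If $\rho$ is rational, then $\alpha_P$ and $\alpha_Q$ are joined by at least two rays, by (P3). If $\rho$ is irrational, then $q=\bar p$. For any angle $\theta$ of $v_P$, the two rays $R(\theta/2)$ and $R((\theta+1)/2)$ then join $c_P$ to $c_Q$. In both cases there is a loop.

Conversely, suppose that there is a loop. If $v_P$ and $v_Q$ lie in one ray class, the result follows from Lemma~\ref{l:rational} and Propositions~\ref{p:nonperiodic} and~\ref{p:periodic}. So assume that they do not. By Lemma~\ref{l:fold}, the image of every loop then contains a loop.

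Let $C$ be a loop of minimal length, and put $C_n=F^{\circ n}(C)$. By minimality and induction, each $C_n$ is a loop of the same length, and $F\colon C_n\to C_{n+1}$ is a homeomorphism. By Lemma~\ref{l:rational} we may assume that the angles of $C$ are irrational.

For large $n$, no vertex of $C_n$ is precritical or preperiodic. By (P2), $C_n$ is then an entire ray class. A finite class with irrational angles is not periodic, so these classes are pairwise distinct. Hence $C_n$ contains no critical value once $n$ is large enough. Lemma~\ref{l:forward} gives a trap whose wall is a loop, and Proposition~\ref{p:closing} gives a loop of rational rays. By Lemma~\ref{l:rational}, $P$ and $Q$ lie in conjugate limbs.
\end{proof}

\section{Closed ray equivalence}\label{s:closed}

In this section we assume that ray equivalence is closed and that $P$ and $Q$ do not lie in conjugate limbs. Every ray class is then compact, and so is a wall. By Theorem~\ref{main1} there are no loops. In particular, no class contains both critical values.

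\begin{lem}\label{l:closedperiodic}
Every periodic ray class is a finite tree.
\end{lem}

\begin{proof}
The angles of a periodic class form a countable compact set, which is forward invariant under an iterate of doubling. Take a minimal invariant subset. An infinite minimal set is perfect and hence uncountable, so this subset is a periodic orbit. Thus the class has a periodic angle and is finite. It is a tree because there are no loops.
\end{proof}

\begin{lem}\label{l:notrap}
There are no traps.
\end{lem}

\begin{proof}
Suppose there is one. Form the sequence \eqref{e:sequence}, and put $V=\bigcup_jD_j$. This open set has measure at most $1/3$, so its boundary is not empty. Any small ball about a point of $\partial V$ meets both $D_j$ and its complement for all large $j$, and so meets $C_j$.

Choose a subsequence of indices $j$ along which $k_j$ has a constant value $k$ and $C_{j+1}$ converges in the Hausdorff metric to a set $C'$. Along this subsequence $C_j$ converges to $F^{\circ k}(C')$. Both limits contain $\partial V$. Since ray equivalence is closed, each limit lies in a single ray class. They therefore lie in the same class, and this class is periodic.

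By Lemma~\ref{l:closedperiodic}, $\partial V$ lies in a finite tree $T$ of rays. The connected set $S\setminus T$ meets $V$ and misses $\partial V$, so it lies in $V$. This gives $\mu(V)=1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main2}]
If the topological mating exists, the quotient is Hausdorff, so ray equivalence is closed. There is no loop by Theorem~\ref{t:epstein}, so $P$ and $Q$ do not lie in conjugate limbs by Theorem~\ref{main1}.

For the converse we keep the assumptions of this section. By Theorem~\ref{t:moore}, it suffices to show that no ray class separates $S$. Suppose that a class $A_0$ does, and put $A_n=F^{\circ n}(A_0)$.

Each $A_n$ separates $S$. For suppose that $A_{n+1}$ does not. Its complement is connected and contains a critical value, so $F^{-1}(S\setminus A_{n+1})$ is connected. This set is dense in $S$ and misses $A_n$, so $A_n$ does not separate $S$ either.

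By Lemma~\ref{l:closedperiodic}, no $A_n$ is periodic. The $A_n$ are therefore pairwise distinct, and for large $n$ they contain no critical value. For such $n$, the map $F\colon A_n\to A_{n+1}$ is a covering between connected graphs. The target has no loops, so this covering is a bijection. By compactness it is a homeomorphism. Lemma~\ref{l:forward} now gives a trap, contradicting Lemma~\ref{l:notrap}.
\end{proof}

\section{Open questions}

Proposition~\ref{p:enlarge} relies on there being only two critical values, both on the same side of the wall. For polynomials with several critical values, a wandering loop may separate them and still be mapped injectively. Is there a pair of polynomials of higher degree whose formal mating has a loop that is mapped injectively by every iterate, but has no loop of periodic rays?

Our proof uses Theorem~\ref{t:rst} only qualitatively, and it gives no bound on the length of a ray connection. For postcritically finite quadratic polynomials outside conjugate limbs, is that length bounded by a polynomial in the size of the postcritical set? A quantitative form of Proposition~\ref{p:enlarge}, for long paths which almost close up, would be a first step.

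\end{document}
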